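# An integral form of Gromov–Witten theory in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gromov–Witten classes of a closed symplectic manifold satisfy the Kontsevich–Manin axioms over $\mathbb Q$, and every prime can occur in their denominators. We prove that, for every closed symplectic manifold, a bulk deformation and an element of Givental's group remove all odd denominators, in all genera at once. The resulting theory over $\mathbb Z[1/2]$ satisfies the Divisor axiom with explicit integral correction terms, and the other axioms unchanged. A version with a corrected splitting axiom holds over $\mathbb Z$.

## 1. Introduction

### 1.1 Notation

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n>0$, with a compatible almost complex structure $J$. Put $H_{\mathbb Z}=H^*(M;\mathbb Z)/\text{torsion}$ and $H=H_{\mathbb Z}\otimes\mathbb Q$, with Poincaré pairing $\eta$ and diagonal class $\Delta$. We identify $H\otimes H$ with $\operatorname{End}H$ so that $\Delta=1$, and write $\dagger$ for adjoints. Koszul signs are understood.

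Let $\mathrm{Eff}\subset H_2(M;\mathbb Z)$ be the monoid generated by the classes of $J$-holomorphic curves. It has finitely many elements below any given energy. Write $N[[q]]$ for the series $\sum_{A\in\mathrm{Eff}}n_Aq^A$ with $n_A\in N$, and $N[[q]]_+$ for those with $n_0=0$. Set $\deg q^A=2c_1(A)$ and $\deg z=\deg z'=2$. For $D\in H^2$ put $\partial_Dq^A=(D\cdot A)q^A$. For a polynomial $b(z)$ put $b^+=(b(z)-b(0))/z$.

A *system* is a family of even $S_k$-equivariant maps
$$\Theta_{g,k}:H^{\otimes k}\to H^*(\overline{\mathcal M}_{g,k};\mathbb Q)[[q]],\qquad 2g-2+k>0.$$
We extend it $q$-linearly, and let $z$ in the $i$-th argument act as $\psi_i$. It is *$\mathfrak o$-integral* if its coefficients on $H_{\mathbb Z}^{\otimes k}$ come from the cohomology $H^*(\overline{\mathcal M}_{g,k};\mathfrak o)$ of the moduli stack. Integrality of vectors and tensors refers to $H_{\mathbb Z}\otimes\mathfrak o$.

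A system is a *cohomological field theory (CohFT) with unit* if
$$\xi^*\Theta_{g,k}(a)=\Theta(a,\Delta),\tag{1}$$
$$\Theta_{g,k+1}(a,1)=\pi^*\Theta_{g,k}(a).\tag{2}$$
Here $\pi$ forgets a point and $\xi$ is any map gluing two points. The right side of (1) is $\Theta_{g_1,k_1+1}\otimes\Theta_{g_2,k_2+1}$ or $\Theta_{g-1,k+2}$, with $\Delta$ inserted at the glued points. Thus (1) is the Splitting axiom together with genus reduction, and (2) is the Fundamental class axiom.

The Gromov–Witten classes form a system $\Omega$. Its Divisor axiom reads $\pi_*\Omega_{g,k+1}(a,D)=\partial_D\Omega_{g,k}(a)$.

### 1.2 Previous results

Castellano [Ca] proved the eight genus zero axioms of Kontsevich and Manin [KM1] over $\mathbb Q$, using Kuranishi atlases. Over $\mathbb Q$ the axioms are known in all genera. See Fukaya–Ono [FO1] and, for global Kuranishi charts, Hirschi [Hi] and Abouzaid–McLean–Smith [AMS2].

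For other coefficients the best results I know are these.

* For semipositive $M$ the genus zero invariants are integers [RT, MS].
* For arbitrary $M$, Bai and Xu [BX1] define integer-valued invariants, following [FO2]. They also construct an associative pair-of-pants product over $\mathbb Z$ [BX2]. Abouzaid and Bai [AB] define invariants in complex cobordism. To my knowledge, no CohFT structure and no general comparison with $\Omega$ has been established for these invariants.
* [AMS2] defines invariants in Morava-local theories. At odd primes they satisfy a splitting axiom corrected by the formal group law. Genus reduction is not proved there for these theories.
* Yan [Ya] proves a Riemann–Roch formula for such theories, and expresses the genus zero Morava $K$-theory invariants of Calabi–Yau threefolds through Gopakumar–Vafa invariants.

### 1.3 New results

For even $\tau\in H[[q]]_+$, let $\Omega^\tau$ be the bulk-deformed theory, with quantum product $\star_\tau$. Call $R\in1+\operatorname{End}(H)[z][[q]]_+$ *symplectic* if $R(z)R(-z)^\dagger=1$. Let $R.\Omega^\tau$ denote Givental's unit-preserving action, recalled in §3. Both operations are invertible.

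For an operator $Q(z)$ with $Q(-z)^\dagger=Q(z)$, define
$$\operatorname{Corr}_Q\Theta(a_1,\dots,a_k)=\sum_i\Theta(a_1,\dots,Q^+a_i,\dots,a_k)-\sum_{\Gamma}\frac{1}{|\operatorname{Aut}\Gamma|}\,\xi_{\Gamma*}\Theta\Big(a,\frac{Q^+(z)+Q^+(z')^\dagger}{z+z'}\Big),$$
where $\Gamma$ runs over stable graphs with one edge. This vanishes if $Q$ does not depend on $z$.

**Theorem A.** *For every $(M,\omega)$ there are $\tau\in H[[q]]_+$ of degree $2$ and a symplectic $R$ of degree $0$ such that $\Theta=R.\Omega^\tau$ has the following properties.*

1. *$\Theta$ is $\mathbb Z[1/2]$-integral in every genus.*
2. *$\Theta$ satisfies the Effective, Symmetry, Grading, Homology, Fundamental class, Zero and Splitting axioms, and genus reduction. The classes in the Homology axiom have coefficients in $\mathbb Z[1/2]$.*
3. *For $D\in H^2_{\mathbb Z}$, the matrix of the quantum connection*
$$Q_D=R^{-1}\circ\big((D+\partial_D\tau)\star_\tau\big)\circ R-zR^{-1}\partial_DR\tag{3}$$
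*is $\mathbb Z[1/2]$-integral, and the Divisor axiom holds in the form*
$$\pi_*\Theta_{g,k+1}(a,Q_D1)=\partial_D\Theta_{g,k}(a)+\operatorname{Corr}_{Q_D}\Theta_{g,k}(a).\tag{4}$$

**Theorem B.** *For every $(M,\omega)$ there is a transformation, in the sense of §3.2, taking $\Omega$ to a $\mathbb Z$-integral system $\Theta$. This system satisfies the Effective, Symmetry, Grading, Homology and Zero axioms. It satisfies (1) with $\Delta$ replaced by a $\mathbb Z$-integral tensor*
$$V\in\Delta+(H\otimes H)[z,z'][[q]]_+.$$
*The operators (3) are $\mathbb Z$-integral. For the associated $\tau$, the unital ring $(H[[q]],\star_\tau)$ is defined over $\mathbb Z[[q]]$.*

The transformation cannot be omitted at any prime.

**Proposition C.** *For every $d\ge2$ there is a smooth projective variety of complex dimension $d+3$ with a genus zero three-point invariant, of integral classes, equal to $\pm(d-1)!/d^{\,d-1}$.*

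I do not obtain the uncorrected Divisor axiom for $\Theta$, nor the uncorrected (1) and (2) at the prime $2$. Torsion in cohomology is discarded, and $\tau$ and $R$ are not canonical.

**Method.** Adding suitable contributions of twisted sectors makes a virtual class $p$-integral (§4). For stable maps these contributions factor into tails, legs and bridges, so they assemble into a Givental transformation (§5). The construction has enough free parameters to reconcile the different primes and to normalize the metric and the unit (§6).

The use of orbifold strata for integrality goes back to [FO2] and Joyce [Jo]. Approximating ordinary cohomology by theories of large height is taken from [AMS1, AMS2]. The sector analysis adapts that of Givental and Tonita [GT] in quantum $K$-theory. The unordered markings in §5 are modelled on Givental's permutation-equivariant theory.

## 2. Input on moduli spaces

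A *chart* $\mathcal X=(\mathcal U,\mathcal E,\sigma)$ consists of an orbifold $\mathcal U=[\mathcal T/G]$ with $G$ compact, a vector bundle $\mathcal E$, and a section $\sigma$ with compact zero locus $X$. Our charts are stably complex: after stabilization, $\mathcal E$ and some $T\mathcal U\oplus\mathbb R^a$ are complex. Put $T^{\rm vir}=T\mathcal U-\mathcal E$.

Equivalences of charts are generated by shrinking, stabilization and change of presentation. They preserve $X$, the class $T^{\rm vir}|_X$ and the rational virtual class $[X]^{\rm vir}$. Fibre products of charts are taken in the derived sense.

We use the following results on global Kuranishi charts [AMS2, HS, Hi].

**(F1)** The space $X_{g,k,A}$ of stable maps is the zero locus of a chart $\mathcal X_{g,k,A}$, unique up to equivalence and equivalent to a smooth chart. The evaluation maps and the domain curve extend over $\mathcal U$. The resulting map to the stack $\mathfrak M_{g,k}$ of prestable curves is a topological submersion.

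**(F2)** Let $\partial\mathcal X$ be the pullback of $\mathcal X_{g,k,A}$ along a map gluing two points of prestable curves. Then $\partial\mathcal X$ is equivalent to
$$\coprod_{A_1+A_2=A}\mathcal X_{g_1,k_1+1,A_1}\times_M\mathcal X_{g_2,k_2+1,A_2}\qquad\text{or}\qquad\mathcal X_{g-1,k+2,A}\times_{M\times M}M.$$
Its normal bundle is the line smoothing the node, with Chern class $-\psi-\psi'$.

**(F3)** $\Omega$ satisfies the Kontsevich–Manin axioms over $\mathbb Q$. This includes the Divisor axiom for $(g,k+1)=(0,3)$ and $A\ne0$.

We use (F2) whether or not the types $(g_i,k_i+1)$ are stable. We also use (F1) and (F2) equivariantly for permutations of markings. The standard construction covers both points, as we now recall.

A point of the thickening consists of a curve, a framing, a vector $e$ in a finite-dimensional space, and a solution of $\bar\partial u+\lambda(e)=0$. The framing is a projective embedding by a power of $\omega_C(\sum x_i)\otimes u^*L$. Two charts are compared through the space carrying both framings and both vectors, with equation $\bar\partial u+\lambda_1(e_1)+\lambda_2(e_2)=0$. Near the zero locus, this space is a stabilization of a group enlargement of each chart.

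For (F2), one frames the glued curve and its partial normalization. Only stability of the *maps* is needed, to make the line bundles ample. These bundles are symmetric in the markings. The remaining choices are made invariantly under a compact group, which may be enlarged by the permutation group.

## 3. Transformations

Everything in this section also holds over $\mathbb Q_p$.

### 3.1 Three operations

Let $T\in H[z][[q]]_+$, let $W\in(H\otimes H)[z,z'][[q]]_+$ be symmetric, and let $R\in1+\operatorname{End}(H)[z][[q]]_+$, all even. For a system $\Xi$ and $a\in H^{\otimes k}$ put
$$\begin{aligned}(T\Xi)_{g,k}(a)&=\sum_m\tfrac1{m!}\,p_{m*}\,\Xi_{g,k+m}(a,T,\dots,T),\\
(W\Xi)_{g,k}(a)&=\sum_\Gamma\tfrac1{|\operatorname{Aut}\Gamma|}\,\xi_{\Gamma*}\Big(\bigotimes_v\Xi_{g(v),k(v)}\Big)(a,W,\dots,W),\\
(R\Xi)_{g,k}(a)&=\Xi_{g,k}(Ra_1,\dots,Ra_k).\end{aligned}$$
Here $p_m$ forgets $m$ points, $\Gamma$ runs over stable graphs, and each edge carries one copy of $W$.

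The first operation with $T=\tau$ constant defines $\Omega^\tau$, which is a CohFT with unit. For symplectic $R$, Givental's action [Gi, PPZ] is
$$R.\Xi=R\,W_R\,T_R\,\Xi,\qquad W_R=\frac{1-R(z)R(z')^\dagger}{z+z'},\qquad T_R=z(1-R(z)1).$$
Our $R$ is the $R^{-1}$ of [PPZ].

The operation $T$ preserves (1), since the forgotten points distribute over the two sides of a node. When a stratum is pulled back by a gluing map, the glued node either lies inside a vertex or is an edge. An edge contributes the excess class $-z-z'$. Hence, if $\Xi$ satisfies (1), then $RW\Xi$ satisfies (1) with $\Delta$ replaced by
$$V=(R(z)\otimes R(z'))^{-1}\big(\Delta-(z+z')W\big).\tag{5}$$
Gluing maps preserve $\psi$-classes, so for a second pair $(r,w)$ we have
$$r\,w\,R\,W\,\Xi=R'\,W'\,\Xi,\qquad R'=Rr,\quad W'=W+(R\otimes R)w.\tag{6}$$

Suppose $T(0)=0$. The product of the $\psi$-classes at the forgotten points vanishes, by dimension, on the divisors making up $\psi_i-p_m^*\psi_i$. So the formula for $T\Xi$ also holds for arguments depending on $z$. If $\Xi$ is a CohFT with unit and product $\star$, then $\int_{\overline{\mathcal M}_{0,3+m}}\psi_4\cdots\psi_{3+m}=m!$ gives
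$$(T\Xi)_{0,3}(a,b,c)=\eta\big(a\star b\star c,\,(1-T^+(0))^{-1}\big).\tag{7}$$

The vector $\mathbf e$ in the next lemma is the vacuum of [Te].

**Lemma 1.** *Let $\Xi$ be a CohFT with unit, let $T(0)=0$, and let $R$ be symplectic. Put $\Theta=RW_RT\Xi$ and $\mathbf e=R^{-1}(1-T^+)$. For even $v\in H[[q]]$, put $K=v\star$ and $Q=R^{-1}KR$. Let $d_v\Theta$ be the first-order variation of $\Theta$ when $\Xi$ varies by $\pi_*\Xi(\,\cdot\,,v)$. Then*
$$\Theta_{g,k+1}(a,\mathbf e)=\pi^*\Theta_{g,k}(a),\qquad\pi_*\Theta_{g,k+1}(a,Q\mathbf e)=d_v\Theta_{g,k}(a)+\operatorname{Corr}_Q\Theta_{g,k}(a).$$

*Proof.* Call the new marking $0$, and let $\delta_{0i}$ be the divisor where it collides with marking $i$. These divisors are disjoint, and
$$b(\psi_i)=b(\pi^*\psi_i)+\delta_{0i}\,b^+(\pi^*\psi_i).\tag{8}$$
Apply (8) at the points carrying $T$, and use (1) on $\delta_{0i}$. This gives
$$(T\Xi)_{g,k+1}\big(a,K(1-T^+)\big)=\sum_m\tfrac1{m!}\,p_{m*}\,\Xi\big(a,v,T(\pi^*\psi),\dots,T(\pi^*\psi)\big).$$
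This class pushes forward to $d_v(T\Xi)$. For $v=1$ it equals $\pi^*(T\Xi)$.

In the graph sum for $\Theta_{g,k+1}(a,Q\mathbf e)$, leg $0$ carries $K(1-T^+)$. Each graph arises from a stable graph of type $(g,k)$ in one of two ways. Either leg $0$ is attached at a vertex, or it is attached at a new trivalent vertex on a leg or an edge.

In the first case apply (8) at that vertex. The terms without $\delta_{0i}$ sum to a class whose pushforward is $d_v\Theta$, and which equals $\pi^*\Theta$ if $v=1$.

All the remaining terms have a trivalent vertex on a leg or an edge. By (7), that vertex acts as $K$. Write $W=W_R$. The total insertion on a leg is
$$KR^+(z)+W(z,0)KR(0)=R(z)Q^+(z).$$
The total insertion on an edge is
$$K\frac{W(z,z')-W(0,z')}{z}+\frac{W(z,z')-W(z,0)}{z'}K+W(z,0)KW(0,z').$$
Substituting the definition of $W_R$ turns this into
$$-R(z)\frac{Q^+(z)+Q^+(z')^\dagger}{z+z'}R(z')^\dagger.$$
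These terms vanish if $v=1$, and in general push forward to $\operatorname{Corr}_Q\Theta$. ∎

### 3.2 Descendants

On spaces of stable maps, write $\psi_i$ for the cotangent class and $\bar\psi_i$ for the class pulled back from $\overline{\mathcal M}_{g,k}$. For even $s\in H[z][[q]]_+$ and $b_i\in H[z][[q]]$ put
$$\widetilde\Omega^s_{g,k}(b)=\sum_{A,m}\frac{q^A}{m!}\,\mathrm{st}_*\Big(\prod_{i\le k}\mathrm{ev}_i^*b_i(\psi_i)\prod_{i>k}\mathrm{ev}_i^*s(\psi_i)\cap[X_{g,k+m,A}]^{\rm vir}\Big),$$
where $\mathrm{st}$ is the map to $\overline{\mathcal M}_{g,k}$. Restricting to $b_i\in H$ defines a system $\Omega^s$. Let $\langle b_1,b_2\rangle^s$ be the analogous sum of integrals over $X_{0,2+m,A}$. With dual bases $\phi_\alpha,\phi^\alpha$ of $H$, define a $q$-linear operator by
$$P_s(az^j)=az^j+\sum_{i+i'=j-1}\sum_\alpha\langle az^i,\phi_\alpha\rangle^s\,\phi^\alpha z^{i'}.$$
It fixes $H$, and its $q^0$-coefficient is the identity. The following is the descendant–ancestor relation of [KM2].

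**Lemma 2.** $\widetilde\Omega^s_{g,k}(b_1,\dots,b_k)=\Omega^s_{g,k}(P_sb_1,\dots,P_sb_k)$.

*Proof.* The class $\psi_i-\bar\psi_i$ is the divisor of nodes that cut off a genus zero curve containing $x_i$ and none of the other first $k$ markings. Write
$$\psi_i^j-\bar\psi_i^j=(\psi_i-\bar\psi_i)\sum_{l=0}^{j-1}\psi_i^l\,\bar\psi_i^{\,j-1-l}$$
and apply (F2), one marking at a time. ∎

By induction on energy, there is a unique $\tau\in H[[q]]_+$ for which $T:=P_\tau(s-\tau)$ satisfies $T(0)=0$. Up to terms depending on coefficients of $s$ of lower energy,
$$\tau_A=s_A(0),\qquad T_A=s_A-s_A(0).$$
Expanding $s=\tau+(s-\tau)$ and applying Lemma 2 with background $\tau$ gives $\Omega^s=T\Omega^\tau$.

The same expansion gives $\langle a,b\rangle^s=\langle a,b\rangle^\tau$ for $a,b\in H$, because a product of $m\ge1$ $\psi$-classes vanishes on $\overline{\mathcal M}_{0,2+m}$. So by the Divisor axiom, the operator $K_D=(D+\partial_D\tau)\star_\tau$ satisfies
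$$\eta(K_Da,b)=\int_MD\,a\,b+\partial_D\langle a,b\rangle^s.\tag{9}$$

**Definition.** A *transformation* is a triple $y=(s,R,W)$ as above, homogeneous of degrees $2$, $0$ and $2n-2$. It takes $\Omega$ to
$$\Theta_y=RW\Omega^s=RWT\Omega^\tau.$$
We attach to $y$ the tensor $V$ of (5), the vector $\mathbf e=R^{-1}(1-T^+)$, and the operators $Q_D$ of (3).

Every $\Theta_y$ is supported on $\mathrm{Eff}$, is symmetric, is homogeneous of the same degree as $\Omega$, and has the same $q^0$-coefficient. So it satisfies the Effective, Symmetry, Grading and Zero axioms. By Poincaré duality it satisfies the Homology axiom, with coefficients in $\mathfrak o$ if it is $\mathfrak o$-integral.

**Lemma 3.** *If $V=\Delta$, then $R$ is symplectic and $W=W_R$. If also $\mathbf e=1$, then $\Theta_y=R.\Omega^\tau$, and it satisfies (1), (2) and (4).*

*Proof.* Put $z'=-z$ in (5) for the first claim. The condition $\mathbf e=1$ says that $T=T_R$. Now (1) follows from (5), and (2) from Lemma 1.

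Apply $\partial_D$ to $\Theta=RW_RT_R\Omega^\tau$. By the Divisor axiom, $\Omega^\tau$ contributes $d_v\Theta$ with $v=D+\partial_D\tau$.

Put $\rho=R^{-1}\partial_DR$. The variations of $R$ and $W_R$ contribute $-\operatorname{Corr}_{-z\rho}\Theta$. The variation $\partial_DT_R=R(-z\rho1)$ is divisible by $z$, and $\psi_0$ vanishes on each $\delta_{0i}$ and on trivalent vertices. So it contributes $\pi_*\Theta(a,-z\rho1)$.

Adding these and using Lemma 1 gives (4). ∎

**Lemma 4.** *If $\Theta_y$ is $\mathfrak o$-integral, so is $V$. If moreover $V=\Delta$, so is $\mathbf e$.*

*Proof.* Suppose $V=\Delta$ and that $\mathbf e$ is integral in energies below $\omega(A)$. Write $\mathbf e_A=\sum_j\mathbf e_{A,j}z^j$. For $a\in H_{\mathbb Z}$ and $k$ large, the class $\Theta_{0,k}(\mathbf e,a,1,\dots,1)$ is integral by Lemma 1. Modulo integral classes, its $q^A$-coefficient is
$$\sum_j\eta(\mathbf e_{A,j},a)\,\psi_1^j.$$
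Since $\int_{\overline{\mathcal M}_{0,k}}\psi_1^{k-3}=1$ and $\eta$ is unimodular, $\mathbf e_A$ is integral.

For $V$, apply the same argument to $\xi^*\Theta=\Theta(\,\cdot\,,V)$ on $\overline{\mathcal M}_{0,k}\times\overline{\mathcal M}_{0,k}$. ∎

## 4. An integrality theorem for charts

Fix a prime $p$. For $h\ge1$, let $F$ be the formal group law over $\mathbb Z_p$ with logarithm $\sum_{i\ge0}x^{p^{hi}}/p^i$. Its exponential is $\varepsilon(x)=x+O(x^{p^h})$.

The torsion points of $F$ over $\overline{\mathbb Q}_p$ form a group isomorphic to $(\mathbb Q_p/\mathbb Z_p)^h$. Identify this group with the character group of $\mathbb Z_p^h$, and write $\varpi_\chi$ for the point corresponding to $\chi$. For $\chi\neq1$, the Newton polygon of $[p]_F$ shows that $\varpi_\chi$ has valuation in $(0,1]$.

For a chart $\mathcal X$, let $I\mathcal U$ be the orbifold of pairs $(x,\gamma)$, where $\gamma:\mathbb Z_p^h\to\operatorname{Aut}(x)$ is a continuous homomorphism. On $I\mathcal U$, a complex bundle $N$ splits into eigenbundles $N_\chi$. The *inertia chart* is $I\mathcal X=(I\mathcal U,\mathcal E_1,\sigma)$. Using Chern roots $x$, define the multiplicative class
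$$\theta(N)=\prod_{x\text{ of }N_1}\frac{x}{\varepsilon(x)}\ \prod_{\chi\ne1}\ \prod_{x\text{ of }N_\chi}\frac1{\varepsilon(x)+_F\varpi_\chi}\ \in H^*(I\mathcal U;\overline{\mathbb Q}_p).$$
If $\gamma$ acts trivially on $N$, then $\theta(N)=1$ for $h$ large relative to $\dim\mathcal U$.

**Lemma 5.** *Let $\mathcal X$ have virtual dimension $2d$, and let $N_1,\dots,N_l$ be line bundles, $l\ge0$. Let $I'\subset I\mathcal X$ be a union of components specified by a condition on the image of $\gamma$, independent of $h$. Suppose that on $I'$ each $N_i$ has a nontrivial character $\chi_i$. Push*
$$\theta(T^{\rm vir})\prod_i\big(\varepsilon(c_1(N_i)-z_i)+_F\varpi_{\chi_i}\big)^{-1}\cap[I']^{\rm vir}$$
*forward to $X$. The coefficient of each monomial $z^j$ is defined over $\mathbb Q_p$. As $h\to\infty$, it stays in a bounded subset of a fixed finite-dimensional space. For large $h$ it has dimension $2(d+l+|j|)$.*

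*Proof.* The Galois group acts on the torsion points by group automorphisms. It therefore permutes the summands, which proves the first claim.

The part $[\mathcal T^\gamma/Z_G(\gamma)]$ of $I\mathcal U$, its virtual class and its collection of eigenbundles depend only on the image of $\gamma$. By compactness, finitely many images occur up to conjugacy, independently of $h$. In the relevant degrees $\varepsilon(x)=x$ for large $h$. The coefficient of $x^i$ in $(x+_F\varpi_\chi)^{\pm1}$ has valuation at least $-i-1$. The ultrametric inequality now bounds the sum, whatever the number of summands.

If $\zeta^{p^h-1}=1$, then $x\mapsto\zeta x$ is an automorphism of $F$ commuting with $\varepsilon$. So replacing each $\varpi_\chi$ by $\zeta\varpi_\chi$ also permutes the summands.

Let $\mu$ be the virtual rank of the non-invariant part of $T^{\rm vir}+\sum N_i$. The term of cohomological degree $2i$ in the coefficient of $z^j$ has dimension $2(d+l-\mu-i)$. The replacement multiplies it by $\zeta^{-\mu-i-|j|}$. For large $h$, only the terms with $\mu+i+|j|=0$ survive the sum. ∎

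Let $f:\mathcal U\to\mathcal Y$ be a map to a closed almost complex quotient orbifold. Let $I_f\mathcal X\subset I\mathcal X$ be the part on which $f\circ\gamma$ is trivial. Put
$$f_\sharp\mathcal X=\mathrm{PD}\,f_*\big(\theta(T^{\rm vir})\cap[I_fX]^{\rm vir}\big)\in H^*(\mathcal Y;\mathbb Q_p).$$

**Theorem 6.** *For all large $h$, the class $f_\sharp\mathcal X$ comes from the stack cohomology $H^*(\mathcal Y;\mathbb Z_p)$.*

The character formula in Step 3 is a form of the Riemann–Roch formula of [Ya]. We derive the version we need.

*Proof.* The statement is invariant under equivalence, so we may take the chart to be smooth.

*Step 1: reduction to a manifold.* Choose a closed stably parallelizable manifold $Y$ and a smooth map $b:Y\to\mathcal Y$ that is onto on integral homology in degrees at most $\dim\mathcal Y$. For instance, take the double of a Euclidean regular neighbourhood of a finite skeleton of the classifying space $B\mathcal Y$. It suffices to show that $b^*f_\sharp\mathcal X$ is integral.

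After a homotopy and a stabilization by $f^*T\mathcal Y$, the map $f$ is a submersion. The chart $\mathcal X\times_{\mathcal Y}Y$ then has inertia chart $I_f\mathcal X\times_{\mathcal Y}Y$. Its virtual tangent bundle is stably $T^{\rm vir}-f^*T\mathcal Y$, and $\gamma$ acts trivially on $f^*T\mathcal Y$. So $f_\sharp$ commutes with this base change for large $h$. We may assume $\mathcal Y=Y$.

*Step 2: duality.* Let $E$ be the $K(h)$-localization of Johnson–Wilson theory. Its coefficient ring is $\mathbb Z_{(p)}[v_1,\dots,v_{h-1},v_h^{\pm1}]$ completed at $(p,v_1,\dots,v_{h-1})$, with Hazewinkel generators $v_i$. We apply $E$ to classifying spaces of orbifolds. Shrink $\mathcal U$ to the interior of a compact orbifold with boundary.

The diagonal of $\mathcal U$ is proper and representable, so it has a Gysin class $\mathrm{diag}_!1$. Slant product with this class is an isomorphism
$$\pi_*L_{K(h)}(E\wedge B\mathcal U_+)\longrightarrow E_c^{\dim\mathcal U-*}(\mathcal U).$$
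For a linear quotient by a finite group, this is the $K(h)$-local self-duality of classifying spaces [St]. The general case follows by Mayer–Vietoris; see also [Ch, AMS1].

Let $\alpha\in E_c^*(\mathcal U)$ be the pullback by $\sigma$ of the Thom class of $\mathcal E$, and let $\kappa$ be its dual. Then $f_*\kappa\in E_d(Y)$, where $d$ is the real virtual dimension.

*Step 3: characters.* Let $L$ be the flat $E^*$-algebra of [HKR]. It contains $\mathbb Q$ and classifies isomorphisms from $(\mathbb Q_p/\mathbb Z_p)^h$ to the torsion of the formal group. Restriction along $BI\mathcal U\times B(\mathbb Z/p^r)^h\to B\mathcal U$, for $r$ large, defines
$$\mathrm{ch}:L\otimes_{E^*}E^*(\mathcal U)\to H^*(I\mathcal U;L).$$
This is an isomorphism for classifying spaces of finite groups [HKR, Theorem C]. By induction over equivariant cells it is an isomorphism for $\mathcal U$, for compact supports, and for $\mathcal U\times\mathcal U$. In particular the Künneth theorem holds after tensoring with $L$.

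Define $\theta$ over $L$ using the formal group of $E$. A line bundle with character $\chi$ and Chern class $x$ has Euler class with character $\varepsilon(x)+_F\varpi_\chi$. By the splitting principle, the character of the Thom class of $N$ is $\theta(N)^{-1}$ times the ordinary Thom class of $N_1$.

The Pontryagin–Thom collapse commutes with taking fixed points. Hence
$$\mathrm{ch}(\mathrm{diag}_!1)=\mathrm{diag}_*\big(\theta(T\mathcal U)^{-1}\big).$$
This is the tensor inverse to the perfect pairing $(\alpha',\beta')\mapsto\int_{I\mathcal U}\alpha'\beta'\,\theta(T\mathcal U)$. Since $\alpha$ is the slant product of $\mathrm{diag}_!1$ with $\kappa$, it follows that for $\beta\in E^*(\mathcal U)$,
$$\langle\beta,\kappa\rangle=\int_{I\mathcal U}\mathrm{ch}(\beta)\,\mathrm{ch}(\alpha)\,\theta(T\mathcal U)=\big\langle\mathrm{ch}(\beta)\,\theta(T^{\rm vir}),[IX]^{\rm vir}\big\rangle.$$
Taking $\beta$ pulled back from $Y$ identifies the rationalization of $f_*\kappa$ with $f_*(\theta(T^{\rm vir})\cap[IX]^{\rm vir})$.

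*Step 4: specialization.* Setting $v_1=\dots=v_{h-1}=0$ and $v_h=1$ gives the group law $F$. Our identification of its torsion points extends this specialization to a homomorphism $L\to\overline{\mathbb Q}_p$.

The spectrum $\overline E=E/(v_1,\dots,v_{h-1})$ has homotopy $\mathbb Z_p[v_h^{\pm1}]$. If $2(p^h-1)>\dim Y+|d|+1$, the Atiyah–Hirzebruch spectral sequence gives $\overline E_d(Y)=H_d(Y;\mathbb Z_p)$, compatibly with rationalization. By Step 3, the image of $f_*\kappa$ in this group is an integral lift of the Poincaré dual of $f_\sharp\mathcal X$. ∎

## 5. The transformation at one prime

Choose closed stably complex manifolds $Z\to M$, including a point, whose dual classes $[Z]$ form a basis of $H^{\rm even}$. This is possible because complex bordism surjects rationally onto homology. Let $H'$ be their $\mathbb Z$-span.

For $A\in\mathrm{Eff}\setminus0$, let $\mathfrak g_A$ be the group of triples
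$$t_A\in H'[z],\qquad r_A\in\operatorname{End}(H_{\mathbb Z})[z],\qquad w_A\in(H_{\mathbb Z}\otimes H_{\mathbb Z})[z,z']\ \text{symmetric},$$
such that $q^A(t_A,r_A,w_A)$ has degrees $(2,0,2n-2)$. It is a full lattice in the finite-dimensional space of possible $q^A$-coefficients of a transformation.

**Proposition 7.** *For each prime $p$ there is a map $\Phi_p$ from $\prod_A(\mathfrak g_A\otimes\mathbb Z_p)$ to transformations over $\mathbb Q_p$ with these properties.*

1. *For $y=\Phi_p(x)$, the system $\Theta_y$ and the operators $Q_D$, $D\in H^2_{\mathbb Z}$, are $\mathbb Z_p$-integral.*
2. *$\Phi_p(x)_A-x_A$ depends only on the $x_B$ with $\omega(B)<\omega(A)$.*
3. *For each $A$ and all but finitely many $p$, we have $\Phi_p(x)_A=x_A$ for all $x$.*

The proof occupies this section. Write $x=(t,r,w)$, with $t=\sum t_Aq^A$, $r=1+\sum r_Aq^A$ and $w=\sum w_Aq^A$.

### 5.1 Decorated maps

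Write $t=\sum_cn_c\,q^{B_c}[Z_c]z^{j_c}$ as a sum of distinct monomials. Suppose first that all $n_c$ are non-negative integers, and take $n_c$ *colours* of type $c$.

A *decorated map* is a stable map with $k$ ordered markings and finitely many unordered extra markings. Each extra marking has a colour, say of type $c$, and a lift of its image to $Z_c$. The *total class* is the class of the map plus the classes $B_c$ of the extra markings.

Decorated maps of total class $A$ have a chart $\mathcal X^t_{g,k,A}$. To construct it, take the fibre products of $\mathcal X_{g,k+m,A'}$ with the manifolds $Z_c$, for all colourings. At each extra marking, add $j_c$ copies of the cotangent line to the obstruction bundle, with zero section. Then divide by $S_m$.

This chart has the same virtual dimension as $\mathcal X_{g,k,A}$. These charts satisfy (F2), and their virtual classes define $\widetilde\Omega^t$.

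For fixed $(g,k,A)$, the chart is a disjoint union of copies of finitely many charts that do not depend on the $n_c$. The numbers of copies are polynomials in the $n_c$. Hence "$h$ large" below is uniform in $t$, and all the classes we construct depend polynomially on the $n_c$.

### 5.2 The twisted sectors

Let $2g-2+k>0$, and consider $f:\mathcal X^t_{g,k,A}\to\overline{\mathcal M}_{g,k}\times M^k$. A point of $I_fX$ is a decorated map $(C,u)$ with an action $\gamma$ that is trivial on the stabilization of $(C,x_1,\dots,x_k)$.

Call a component of $C$ *essential* if this stabilization does not contract it. Take the union of the components on which $\gamma$ is the identity. The *head* consists of those connected components of this union that contain an essential component.

The contracted locus consists of rational trees, each lying over a smooth unmarked point, a marking or a node. So every connected component of the closure of the complement of the head has genus zero, and is of one of three kinds:

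* a *tail*, attached at one node and containing no $x_i$;
* a *leg*, attached at one node and containing one $x_i$;
* a *bridge*, attached at two nodes and containing no $x_i$.

Call these *pieces*. At an attaching node, $\gamma$ preserves the adjacent sphere of the piece. It acts nontrivially on that sphere, by the definition of the head. It therefore acts by a nontrivial character on the tangent line there, and so on the smoothing line of the node.

The connected components of the head, joined by the bridges, form a stable graph $\Gamma$ of type $(g,k)$. Conversely, take a stable graph, decorated maps with trivial action at its vertices, and pieces whose actions are nontrivial on the tangent lines at the attaching points. Gluing gives a point of $I_fX$ with exactly that head. Isomorphisms of the glued objects are isomorphisms of these data.

This description respects virtual classes. A node whose smoothing line has a nontrivial character persists in every $\gamma$-invariant deformation. So the decomposition is locally constant on $I_f\mathcal U$. The finite cover on which one attaching node is chosen is an open and closed part of $I(\partial\mathcal U)$. The orientations agree, since the smoothing line has no invariant part.

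Taking inertia commutes with equivalences and with fibre products over $M$. Apply (F2) at the attaching nodes one after another. The virtual class of the sector is then the fibre product of the virtual classes of the vertices and pieces. It is divided by $|\operatorname{Aut}\Gamma|\prod_vm_v!$, where $m_v$ is the number of tails at $v$.

The bundle $T^{\rm vir}$ is the sum of those of the vertices and pieces, plus the smoothing line minus $TM$ for each attaching node. For large $h$, the vertices and the copies of $TM$ have $\theta=1$. The smoothing line at the $i$-th marking of a piece has $\theta$ equal to
$$\vartheta_i(z)=\big(\varepsilon(-z-\psi_i)+_F\varpi_{\chi_i}\big)^{-1},$$
where $z$ is the cotangent class on the head.

For $S\subset\{1,2\}$, let $I^S_{l,A}\subset I\mathcal X^t_{0,l,A}$ be the part where $\gamma$ acts nontrivially on the tangent lines at the markings in $S$. Write $\{I\}=\theta(T^{\rm vir})\cap[I]^{\rm vir}$, and put
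$$\begin{aligned}T_h(z)&=\sum_Aq^A\,\mathrm{ev}_{1*}\big(\vartheta_1(z)\cap\{I^{1}_{1,A}\}\big),\\
R_h(z)a&=a+\sum_Aq^A\,\mathrm{ev}_{1*}\big(\vartheta_1(z)\,\mathrm{ev}_2^*a\cap\{I^{1}_{2,A}\}\big),\\
W_h(z,z')&=\sum_Aq^A(\mathrm{ev}_1\times\mathrm{ev}_2)_*\big(\vartheta_1(z)\vartheta_2(z')\cap\{I^{1,2}_{2,A}\}\big).\end{aligned}$$
Only $A\neq0$ occurs, by stability.

Summing over tails changes the background from $t$ to $t+T_h$. So for large $h$, the class $f_\sharp\mathcal X^t_{g,k,A}$ evaluated on $a_1,\dots,a_k$ is the $q^A$-coefficient of
$$\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\,\xi_{\Gamma*}\Big(\bigotimes_v\widetilde\Omega^{\,t+T_h}_{g(v),k(v)}\Big)(R_ha_1,\dots,R_ha_k,W_h,\dots,W_h).\tag{10}$$

### 5.3 The limit of large height

Fix a non-principal ultrafilter on the set of heights. By Lemma 5, each coefficient of $T_h,R_h,W_h$ has a limit over $\mathbb Q_p$ along it.

The complex virtual dimensions of $\mathcal X^t_{0,1,A}$ and $\mathcal X^t_{0,2,A}$ are $n-2+c_1(A)$ and $n-1+c_1(A)$. By the last part of Lemma 5, the limits $T_\infty,R_\infty,W_\infty$ are therefore homogeneous of degrees $2$, $0$ and $2n-2$. In particular their $q^A$-coefficients are polynomials in $z,z'$.

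Each coefficient of (10) involves only finitely many coefficients of $T_h,R_h,W_h$. By Lemma 2, the limit of (10) is $\Theta_{y^0}$, where
$$y^0=(s,R^0,W^0),\qquad s=t+T_\infty,\quad R^0=P_sR_\infty,\quad W^0=(P_s\otimes P_s)W_\infty.$$

Apply Theorem 6 to $[\mathcal X^t_{g,k,A}/S_k]\to[\overline{\mathcal M}_{g,k}\times M^k/S_k]$. Integrality is a closed condition, so we obtain:

$(*)$ *Each coefficient of $\Theta_{y^0}$, viewed as a class on $\overline{\mathcal M}_{g,k}\times M^k$, comes from $S_k$-equivariant cohomology with coefficients in $\mathbb Z_p$.*

Polynomiality defines $y^0$ for all $n_c\in\mathbb Z_p$. Statement $(*)$ persists because $\mathbb N$ is dense in $\mathbb Z_p$.

### 5.4 The quantum connection

We show that $Q_D$ is integral for $y^0$. Again we may assume $n_c\in\mathbb N$.

On $\mathcal X^t_{0,k,A}$ with $k\ge3$, consider the nodes $\nu$ that separate $x_1$ from all of $x_2,\dots,x_k$. Let $d_\nu$ be the value of $D$ on the total class of the side containing $x_1$. The weighted boundary divisor $\sum d_\nu\delta_\nu$, together with a line bundle on $M$ with Chern class $D$, defines a line bundle $\mathcal L$ with
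$$\lambda:=c_1(\mathcal L)=\mathrm{ev}_1^*D+\sum_\nu d_\nu\delta_\nu.$$

**Claim 1.** *On $I_f\mathcal X$, the action of $\gamma$ on $\mathcal L$ is trivial.*

The nodes in question lie along a chain of spheres $C_1,\dots,C_l$ from an essential component to $x_1$. Let their weights be $d_1,\dots,d_l$, and put $d_{l+1}=0$. Suppose $\gamma$ rotates $C_i$ by the character $\chi_i$, and put $\chi_0=1$.

The $i$-th smoothing line has character $\chi_i\chi_{i-1}^{-1}$. So $\mathcal L$ has character $\prod_i\chi_i^{\,d_i-d_{i+1}}$.

The integer $d_i-d_{i+1}$ is the value of $D$ on the total class of $C_i$ and everything attached to it away from its two poles. The rotation group acts freely away from the poles and preserves the decorated map. So this integer is divisible by the order of $\chi_i$, which proves the claim.

**Claim 2.** *On the boundary where a two-pointed curve of total class $B$ containing $x_1$ splits off, $\lambda$ restricts to $\lambda'-(D\cdot B)\bar\psi_1$. Here $\lambda'$ is the corresponding class on the other factor.*

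Let $x_0$ be the attaching point of the two-pointed curve. For each of its nodes, let $C_\nu$ be the side not containing $x_0$, and let $d_\nu$ be the value of $D$ on its total class. On the universal curve, consider the class
$$u^*D+\sum_{x\text{ extra}}(D\cdot B_{c(x)})[x]+\sum_\nu d_\nu[C_\nu]-(D\cdot B)[x_0].$$
It has degree zero on every component of every fibre. The fibres are simply connected, so it is pulled back from the base. Restricting it to $x_0$ and $x_1$ gives the relation of [LP]:
$$\mathrm{ev}_1^*D+\sum_{x_1\in C_\nu}d_\nu\delta_\nu=\mathrm{ev}_0^*D+(D\cdot B)\psi_0.$$
The attaching node adds $(D\cdot B)(-\psi-\psi_0)$ to $\lambda$, where $\psi$ is the cotangent class on the other factor. The weights of the nodes on that factor increase by $D\cdot B$, which adds $(D\cdot B)(\psi-\bar\psi_1)$. Summing proves the claim.

Now add $\mathcal L$ to the obstruction bundle, with zero section. By Claim 1, for large $h$ this simply inserts $\lambda$ on every sector in §5.2.

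Apply Claim 2 to the leg at $x_1$, and again to the boundary terms in the proof of Lemma 2. A term $q^Bbz^j$ of $R^0a_1$, with $b\in H$, then becomes the insertion
$$q^B\,\mathrm{ev}_1^*b\ \bar\psi_1^{\,j}\big(\lambda-(D\cdot B)\bar\psi_1\big)$$
in the theory with background $s$. In the weights defining $\lambda$, each insertion of $s$ counts with its $q$-degree.

By (F2) and (9), inserting $\lambda\,\mathrm{ev}_1^*b$ is the same as inserting $K_Db$. The first leg therefore carries
$$(K_D-z\partial_D)R^0a_1=R^0Q_Da_1.$$
By Theorem 6 and passage to the limit, $(\Theta_{y^0})_{0,k}(Q_Da_1,a_2,\dots,a_k)$ is integral for all integral $a_i$. The induction in the proof of Lemma 4 shows that $Q_Da_1$ is integral.

### 5.5 The parameters $r$ and $w$

Define
$$\Phi_p(x)=y=\big(s,\ R^0r,\ W^0+(R^0\otimes R^0)w\big).$$
By (6), $\Theta_y=r\,w\,\Theta_{y^0}$. The operator $Q_D$ changes to $r^{-1}Q_Dr-zr^{-1}\partial_Dr$, which is integral. The operation $r$ clearly preserves integrality. It remains to treat $w$.

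Expand $w\Theta_{y^0}$ as a sum over stable graphs $\Gamma$ whose vertices and edges are labelled by elements of $\mathrm{Eff}$. The vertex classes have equivariant integral lifts by $(*)$.

Each $w_B$ is a $\mathbb Z_p$-combination of symmetrizations of tensors $a\otimes b$ and of squares $a\otimes a$ with $a$ even. So it has an $S_2$-equivariant integral lift on $(M\times BU(1))^2$.

All these classes have even degree. By Steenrod's construction, the $m$-th external power of an even integral class lifts to $S_m$-equivariant integral cohomology. Hence the product of the vertex and edge classes lifts integrally to
$$\Big[\prod_v\big(\overline{\mathcal M}_{g(v),k(v)}\times M^{k(v)}\big)\Big/\operatorname{Aut}\Gamma\Big].$$
The map from this orbifold to $\overline{\mathcal M}_{g,k}\times M^k$ is proper, oriented and representable. Its Gysin map is therefore defined integrally. It produces the term of $\Gamma$, including the factor $1/|\operatorname{Aut}\Gamma|$. This proves property 1.

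For property 2, suppose a piece of total class $A$ has an extra marking with $\omega(B_c)\ge\omega(A)$. Then the map is constant and there is no other extra marking. Such a piece is unstable or has no automorphisms, so it does not occur.

Thus the $q^A$-coefficients of $T_\infty,R_\infty,W_\infty$ depend only on coefficients of $t$ of lower energy. The same holds for $R^0$ and $W^0$, because $P_s$ fixes $H$. Property 2 follows.

For property 3, the automorphism groups of one- and two-pointed decorated genus zero maps of total energy at most $\omega(A)$ have bounded order. The bound does not depend on $t$. For $p$ above this bound there are no pieces in that range of energies, so $\Phi_p(x)_A=x_A$. This completes the proof of Proposition 7. ∎

## 6. Proofs of Theorems A and B

Let $\mathfrak o$ be $\mathbb Z$ or $\mathbb Z[1/2]$. Call a rational transformation *good* if it lies in the image of $\Phi_p$ for every prime $p$ that is not invertible in $\mathfrak o$. For good $y$, the system $\Theta_y$ and the operators $Q_D$ are $\mathfrak o$-integral.

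List $\mathrm{Eff}\setminus0$ as $A_1,A_2,\dots$ in order of non-decreasing energy. Call an initial segment $y_{A_1},\dots,y_{A_{i-1}}$ *admissible* if it agrees with some $\Phi_p(x^p)$ for each such $p$. Put $A=A_i$.

By property 2, the values of $y_A$ that extend the agreement at $p$ form a coset of $\mathfrak g_A\otimes\mathbb Z_p$. By property 3, this is the zero coset for almost all $p$. Since $\mathbb Q/\mathbb Z=\bigoplus_p\mathbb Q_p/\mathbb Z_p$, we conclude:

$(**)$ *The values of $y_A$ that extend an admissible segment form a non-empty coset of $\mathfrak g_A\otimes\mathfrak o$.*

In particular, every admissible segment extends to a good transformation.

**Proof of Theorem B.** Take $\mathfrak o=\mathbb Z$ and any good $y$. The statements about $\Theta_y$, $V$ and $Q_D$ follow from §3.2, equation (5) and Lemma 4.

Contracting $\Theta_{0,3}$ with $V(0,0)$ defines an integral product $\bullet$ on $H_{\mathbb Z}[[q]]$. By (5) and (7), the map
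$$a\mapsto(1-T^+(0))^{-1}\star_\tau R(0)a$$
is an isomorphism from $\bullet$ to $\star_\tau$ over $\mathbb Q[[q]]$. The unit of $\bullet$ is $(1\bullet)^{-1}1$. It is integral, since $1\bullet$ is an integral operator whose $q^0$-coefficient is the identity. ∎

**Proof of Theorem A.** Take $\mathfrak o=\mathbb Z[1/2]$. By §3.2 and Lemma 3, it suffices to find a good $y$ with $V=\Delta$ and $\mathbf e=1$.

The coefficients $V_A$ and $\mathbf e_A$ depend only on $y_A$ and on coefficients of lower energy. Adding $(t,r,w)\in\mathfrak g_A\otimes\mathfrak o$ to $y_A$ changes them as follows:
$$V_A\mapsto V_A-r(z)-r(z')^\dagger-(z+z')w,\qquad\mathbf e_A\mapsto\mathbf e_A-r(z)1-t^+.\tag{11}$$

*Normalizing $V$.* Take an admissible segment on which $V$ agrees with $\Delta$, and let $A$ be the next class. Extend the segment to a good $y$. Then $V_A$ is integral by Lemma 4.

Put $r(z)=\tfrac12V_A(z,-z)$. By the symmetry of $V_A$, the polynomial $V_A-r(z)-r(z')^\dagger$ vanishes at $z'=-z$. It therefore equals $(z+z')w$, with $w$ integral and symmetric. By $(**)$ and (11), we can extend the segment so that $V_A=0$.

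Repeating this extends the segment to a good $y$ with $V=\Delta$. This is the only place where $2$ is inverted.

*Normalizing $\mathbf e$.* Take an admissible segment on which $V$ and $\mathbf e$ agree with $\Delta$ and $1$, and let $A$ be the next class. Extend the segment to a good $y$ with $V=\Delta$. Then $\mathbf e_A$ is integral by Lemma 4.

Write $\mathbf e_A=e'(z)+\varphi(z)[\mathrm{pt}]$, where $e'$ has no component in $H^{2n}$. Put
$$r(z)a=\eta(a,[\mathrm{pt}])\,e'(z)-\eta(a,e'(-z))\,[\mathrm{pt}],$$
$$t=z\varphi(z)[\mathrm{pt}],\qquad w=-\frac{r(z)+r(z')^\dagger}{z+z'}.$$
We have $r(z)+r(-z)^\dagger=0$, so $w$ is an integral polynomial. Also $r(z)1=e'(z)$, and $(t,r,w)$ lies in $\mathfrak g_A\otimes\mathfrak o$. By (11), adding this triple keeps $V_A=0$ and makes $\mathbf e_A=0$.

Induction on the length of the segment produces the required $y$. ∎

## 7. Proof of Proposition C

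Let $S=\mathbb P(\mathcal O\oplus\mathcal O(1))\to\mathbb P^{d-1}$, with disjoint sections $S_0$ and $S_\infty$. Let $M$ be the projective completion of
$$N=\mathcal O(-S_0)\oplus\mathcal O(-S_\infty)^{\oplus2}$$
over $S$. Let $A$ be the class of a fibre of $S\to\mathbb P^{d-1}$ in the zero section.

A curve of class $dA$ lies over a point of $\mathbb P^{d-1}$ and has degree zero on the divisor at infinity. Over such a point, that divisor is base-point free and contracts only the zero section. So $X_{0,0,dA}$ is a bundle over $\mathbb P^{d-1}$ with fibre $\overline{\mathcal M}_{0,0}(\mathbb P^1,d)$.

This space is smooth of dimension $3d-3$. The obstruction spaces $H^1(u^*N)$ form a bundle of the same rank, and the unpointed invariant is its Euler number.

We integrate over the fibre by $\mathbb C^*$-localization, as in [FP]. The equivariant parameter $\epsilon$ becomes the hyperplane class of $\mathbb P^{d-1}$, up to sign.

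One summand of $N$ has weight zero at $0\in\mathbb P^1$, and another has weight zero at $\infty$. So on any fixed locus whose graph has a vertex of valence at least two, the obstruction bundle has a trivial factor and contributes zero. Only the cover $x\mapsto x^d$ remains. It has $d$ automorphisms.

The tangent weights at this cover are $\pm j\epsilon/d$ for $2\le j\le d$. Each of the three summands of the obstruction space has Euler class $\pm(d-1)!\,(\epsilon/d)^{d-1}$. The fibre integral is therefore
$$\pm\frac1d\cdot\frac{((d-1)!)^3(\epsilon/d)^{3d-3}}{(d!)^2(\epsilon/d)^{2d-2}}=\pm\frac{(d-1)!}{d^{\,d+2}}\,\epsilon^{d-1}.$$
Let $D$ be the pullback of $[S_0]$ to $M$, so that $D\cdot A=1$. Three insertions of $D$ multiply the invariant by $d^3$, giving $\pm(d-1)!/d^{\,d-1}$. ∎
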